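\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ga}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title{Regulators and periods of Siegel threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
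We compute the regulator of the Eisenstein classes in the rank four motives of Siegel threefolds, in all weights and at every twist where its target has rank one. It differs from Beilinson's prediction by the same factor by which the critical values differ from Deligne's. This factor depends only on a sign, and we prove that its two values are inverse to each other. Beilinson's formula follows, up to a rational number, over $\Q$ for the motives of even weight viewed with rational coefficients, and over every imaginary abelian field in all weights.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a pure motive over $\Q$ of weight $w$, with coefficients in a number field $E$, and let $n>w/2+1$ be an integer. Write $\Ext^1(\R,M(n))$ for the extension group in real Hodge structures with an action of $F_\infty$. Its determinant over $E\otimes\R$ carries Deligne's $E$-structure $\D(M,n)$. Beilinson's conjecture \cite{Be1} contains the following assertion.
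\begin{itemize}
\item[(B)] \emph{There is a space of motivic cohomology classes whose regulator is an $E$-structure $\K$ of $\Ext^1(\R,M(n))$, and $\det\K=L(M,n)\,\D(M,n)$.}
\end{itemize}
The conjecture also says that these classes are integral and exhaust the integral motivic cohomology. We shall be concerned with (B) only.

Fix integers $k\geq k'\geq0$ and put $w=k+k'+3$. Let $S$ be the Siegel threefold and let $\V$ be the motivic sheaf of weight $k+k'$ attached to the representation of $\mathrm{GSp}_4$ of highest weight $(k,k')$. Let $\Pi$ be a globally generic cuspidal representation of $\mathrm{GSp}_4(\A)$, of any level, with central character of finite order, which contributes up to a twist to $H^3(S,\V)$. Assume that $\Pi$ is \emph{of general type}, that is, its transfer to $\GL_4$ is cuspidal. Let $E$ be a CM field over which $\Pi$ is defined. Then $\Pi$ cuts out of $H^3(S,\V)$ the realizations of a motive $M=M(\Pi)$ of rank four over $E$, with $L(M,s)=L(s-w/2,\Pi)$. The critical integers are $k'+2,\dots,k+2$. To their right, $\Ext^1(\R,M(n))$ has rank one exactly when
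\begin{equation}\label{range}
k+3\leq n\leq w.
\end{equation}
For these $n$, products of two Eisenstein symbols can be pushed forward to $H^4_{\mathcal M}(S,\V(n))$. Their regulators span an $E$-subspace $\K(\Pi,n)$ of $\Ext^1(\R,M(n))$.

This space was studied by Lemma \cite[Thm.~1.2]{Le} for $n=w-1$, with $k$ odd, $k'$ even, $k>k'>0$, $k\neq3$ and $k'\neq2$. He expresses it as $\D$ times a non-critical $L$-value times a factor which involves the occult period of Harris \cite{Ha2}. That factor is expected to be algebraic, but is left undetermined. Our main result is the following.

\begin{thm}\label{main}
Let $k\geq k'\geq 0$ and let $\Pi$ be of general type. There are elements $\kappa^\pm(\Pi)$ of $(E\otimes\R)^\times/E^\times$ with these properties.
\begin{itemize}
\item[(i)] For every $n$ in the range \eqref{range},
$$\K(\Pi,n)=\kappa^{(-1)^n}(\Pi)\,L(M,n)\,\D(M,n).$$
\item[(ii)] We have $\kappa^{\pm}(\Pi\otimes\chi)=\kappa^{\pm\chi(-1)}(\Pi)$ for every $E$-valued Dirichlet character $\chi$. If $(w+1)/2\leq m\leq k+2$ and $L(M,m)\neq0$, then
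$$\kappa^{(-1)^m}(\Pi)=c^+(M(m))/L(M,m),$$
where $c^+$ is Deligne's period.
\item[(iii)] We have $\kappa^+(\Pi)\,\kappa^-(\Pi)=1$.
\end{itemize}
\end{thm}

\begin{cor}\label{odd}
Assume that $k+k'$ is odd, and let $n$ be in the range \eqref{range}. Then \textup{(B)} holds over $\Q$ for $M$, viewed as a motive with coefficients in the maximal totally real subfield of $E$, or in $\Q$.
\end{cor}

\begin{cor}\label{imag}
For all $k\geq k'\geq0$ and all $n$ in the range \eqref{range}, \textup{(B)} holds, with coefficients in $E$, for $M$ over any imaginary abelian field.
\end{cor}

\begin{cor}\label{nonzero}
Let $A\to S$ be the universal abelian surface of infinite level. Then $H^{N+4}_{\mathcal M}(A^N,\Q(n))\neq0$ whenever $N\geq0$ and $N/2+3\leq n\leq N+3$.
\end{cor}

We add some comments on these statements.
\begin{itemize}
\item Cor.~\ref{odd} covers all the weights treated in \cite{Le}. It involves no auxiliary period, no non-vanishing hypothesis and no unspecified algebraic factor.
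\item The best possible statement is $\kappa^\pm(\Pi)=1$, which gives (B) for $M$ over $\Q$ with coefficients in $E$. We do not prove it. By (ii) it is equivalent to Deligne's conjecture \cite{De} for the Dirichlet twists of $M$. When $k+k'$ is odd, the components of $\kappa^\pm(\Pi)$ have algebraic absolute value, and only their arguments remain unknown.
\item The classes for general weights appear in \cite{LSZ}, and their $p$-adic regulators are computed in \cite{LZ}. In \cite{LPSZ}, products of two critical values are expressed by a period of coherent cohomology. Horawa and Prasanna \cite{HP} compare that period with Deligne's periods, assuming Deligne's conjecture. Up to algebraic numbers and powers of $\pi$, a relation equivalent to (iii) is deduced for $k'>3$ by Loeffler and Rivero \cite[\S1]{LR} from their work and that of Morimoto; see also \cite{Ch}. Our proof of (iii) is different.
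\end{itemize}

Parts (i) and (ii) come from evaluating one zeta integral, that of Novodvorsky, at two points. At one it computes the regulator, and at the other it is a cup product in coherent cohomology, as in \cite{Ha2,LPSZ}. For (iii) we lift the holomorphic member of the packet to a definite $\mathrm O(6)$, and the generic member to holomorphic forms on $\mathrm O(4,2)$. This gives (iii) up to a constant independent of $\Pi$, which we evaluate on an endoscopic representation. The use of theta lifts to study these periods goes back to Harris and Kudla \cite{HK}, and the reduction to the endoscopic case is an idea of Chen and Ichino \cite{CI}. We use Arthur's classification \cite{Ar,GT} throughout.

Sections 2 and 3 fix conventions and define the periods. Section 4 turns the regulator into an integral, which is evaluated in section 5. The period relation is proved in section 6, and section 7 concludes.

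\section{Notations and conventions}

2.1. We take $G=\mathrm{GSp}_4$, its multiplier $\nu$, the subgroup $\iota:H=\GL_2\times_{\mathbb G_m}\GL_2\to G$, the group $K=\mathrm U(2)$, its representations $\tau_{(\lambda_1,\lambda_2)}$, the spaces $\p^\pm$ and the root vectors $X_{(r,s)}$ as in \cite{Le}. Bases of representations of $K$ are always defined over $\Q(i)$. Put
$$a=w/2,\qquad b=(k-k'+1)/2,\qquad \tau=\tau_{(k'+1,-k-3)}.$$
Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. Whittaker functions on $G$ are taken for the character $\psi(-x-y)$, where $x$ and $y$ are the coordinates of the simple roots. Hecke characters have finite order, and $\chi(-1)$ means $\chi_\infty(-1)$. Our $L$-functions have no archimedean factor. We write $[G]=G(\Q)\backslash G(\A)$, and similarly for other groups.

\medskip
2.2. All objects come in families indexed by the embeddings $E\to\C$, and we freely replace $E$ by a larger CM field. Let $\Gamma=\mathrm{Aut}(\C/\Q(i))$. A family is called \emph{rational} if it is $\Gamma$-equivariant. Thus a family of numbers is rational when it lies in $E\otimes\Q(i)\subset E\otimes\C$. We write $x\sim y$ if $x$ is $y$ times a rational unit. As $E$ is CM, complex conjugation preserves rationality. Nothing is lost by these conventions:
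\begin{equation}\label{descent}
\text{an element of $E\otimes\R$ which becomes rational over some $E'\supset E$ lies in $E$.}
\end{equation}
For $\sigma\in\Gamma$, define $t=t_\sigma\in\widehat{\mathbb Z}^\times$ by $\sigma\psi(x)=\psi(tx)$ on $\A_f$, and put
$$\gamma_\sigma=\diag(t,t,1,1),\qquad\gamma'_\sigma=\diag(t,1,t^{-1},1).$$
Gauss sums satisfy $\sigma\ga(\chi)={}^\sigma\!\chi(t)\ga({}^\sigma\!\chi)$. We have $L(j,\chi)\sim\pi^j\ga(\chi)$ if $j\geq1$ and $\chi(-1)=(-1)^j$.

\medskip
2.3. Unless otherwise stated, our measures give rational volume to compact open subgroups and volume one to maximal compact subgroups at infinity. On the Siegel space of degree $g$ they induce $\det(Y)^{-g-1}dX\,dY$. The Tamagawa measure of $\Sp_4$ is a rational multiple of $\pi^{-3}$ times this one. Petersson products are written $\langle\ ,\ \rangle$.

\medskip
2.4. We use Deligne's canonical models, as does \cite{Le}. Thus $\sigma$ carries the identity component of $S$ to the component of $\gamma_\sigma$, and $\ga(\chi)\,\chi\circ\nu$ is a rational function on $S$. The $\chi^{-1}\circ\nu$-part of $H^0(S)$ is the Artin motive $[\chi]$. A holomorphic form $g$ of weight $\ell$ on $\GL_2$ has a Whittaker function $y^{\ell/2}e^{-2\pi y}W_g(h_f)$, and the Galois action is given by
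\begin{equation}\label{Wg}
\sigma W_g(h)=W_{{}^\sigma\!g}(\diag(t,1)h).
\end{equation}
In such formulas, functions are understood to be multiplied by $|\det|^{\ell/2}$ in weight $\ell$, and by $|\nu|^{(k+k')/2}$ on $G$. We suppress these twists. In the integrals below they multiply to an integral power of $|\nu|$.

\medskip
2.5. Let $j\geq1$, and let $\alpha,\beta$ be characters with $\alpha\beta(-1)=(-1)^j$. Let $I_j(\alpha,\beta)$ be the space of smooth functions on $\GL_2(\A_f)$ with
$$\phi\left(\begin{pmatrix}x&*\\&y\end{pmatrix}h\right)=\alpha(x)\beta(y)|x/y|^{j/2}\phi(h).$$
The group $\Gamma$ acts on values. Let $\E_l(\phi,s)$ be the Eisenstein series of the flat section of exponent $s$ through $\phi$, whose archimedean component has weight $l$ and value $1$ at the identity. Put $\E_l(\phi)=\E_l(\phi,j/2)$, assuming $\alpha\neq\beta$ if $j=2$. Then $\E_j(\phi)$ is holomorphic, and its Fourier expansion shows that $\ga(\alpha)\E_j(\phi)$ is rational when $\phi$ is.

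\section{Motives for $\mathrm{GSp}(4)$}

\subsection{Cohomology of Siegel threefolds}
Let $\mathcal G$ be the set of globally generic cuspidal representations $\Pi$ of $G(\A)$, with central character $\omega$ of finite order, such that $\Pi_\infty$ contains the discrete series of $\Sp_4(\R)$ of minimal $K$-type $\tau$. Such a $\Pi$ is of general type or \emph{endoscopic}. In the second case its transfer is $\rho_1\boxplus\rho_2$, where $\rho_1$ and $\rho_2$ are generated by newforms of weights $w+1$ and $2b+1$ and character $\omega$. Every such pair occurs.

Each $\Pi\in\mathcal G$ is tempered \cite{Ca} and has multiplicity one. If $\Pi$ is of general type, replacing $\Pi_\infty$ by the holomorphic member of its packet gives a cuspidal representation $\Pi^H$ of multiplicity one \cite{GT}.

By the theorem of Jacquet and Shalika, the unramified Hecke eigenvalues of $\Pi$ do not occur in Eisenstein series. By \cite{Fr}, their generalized eigenspace in $H^*(S,\V)$ is therefore cuspidal. It lies in degree three and is the same with compact supports. Let $M=M(\Pi)$ be the multiplicity space of $\check\Pi_f$ in $H^3(S,\V)$, in Betti and in de Rham cohomology. If $\Pi$ is of general type, $M$ has the Hodge types
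$$(w,0),\quad(k+2,k'+1),\quad(k'+1,k+2),\quad(0,w),$$
each once, and its $L$-function is $L(s-a,\Pi)$ \cite{We}. If $\Pi$ is endoscopic, only the two middle types occur. Cup products give $M(\Pi\otimes\chi)=M\otimes[\chi]$ and a perfect pairing $M\otimes M(\check\Pi)\to E(-w)$. Its de Rham realization is $(2\pi i)^{-w}\int_S$.

\subsection{Differential forms}
We identify $f\in\Pi_f$ with its Whittaker function $W_f$, and let $\Gamma$ act by
\begin{equation}\label{Wf}
\sigma W_f(g)=W_{{}^\sigma\!f}(\gamma'_\sigma\gamma_\sigma g).
\end{equation}
Embed $\tau$ in the Whittaker model of $\Pi_\infty$ as in \eqref{mor} below. Then $f$ defines a cusp form $f(v)$ for each $v\in\tau$. Let $f_\ell$ be the one attached to the basis vector of weight $(\ell-2b-1,-\ell)$.

The algebraic representation of highest weight $(k,k')$ contains a copy of $\tau_{(k,-k')}$ generated by an extremal vector. Let $(v_\mu)$ be a weight basis of it and $(v_\mu^*)$ the dual basis. We have $\p^+=\tau_{(2,0)}$ and $\bigwedge^2\p^-=\tau_{(-1,-3)}$. So multiplication of binary forms is a $K$-map $\p^+\otimes\bigwedge^2\p^-\otimes\tau_{(k',-k)}\to\tau$. The harmonic form attached to $f$ is
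\begin{equation}\label{cocycle}
[f]:Y\longmapsto\sum_\mu v_\mu\otimes f(Y\cdot v_\mu^*).
\end{equation}
It is a closed, rapidly decreasing $(1,2)$-form of total Hodge type $(k'+1,k+2)$. Since $\Pi_f$ is irreducible, there is a unit $P=P(\Pi)$ of $E\otimes\C$ such that $[f]/P$ has rational image in $\gr_F^{k'+1}H^3_{dR}$ for all rational $f$.

\subsection{Periods and extensions}
Let $\eta_j\in M_\C$ be of type $(j,w-j)$ and map to a basis of $\gr^j_FM_{dR}$. Define $Q_W$ and, for $\Pi$ of general type, $Q_H$ by
$$F_\infty\eta_{k+2}=Q_W\eta_{k'+1},\qquad F_\infty\eta_w=Q_H\eta_0.$$
For $\Pi$ of general type, let $c^\pm$ be the determinant of $M_B^\pm\otimes\C\to(M_{dR}/F^{k+2})\otimes\C$. Then $c^+(M(m))=(2\pi i)^{2m}c^{(-1)^m}$. Finally, put $\delta=(2\pi i)^{-2w}\ga(\omega)^2$.

\begin{lem}\label{per}
\textup{(a)} If $\Pi$ is of general type, then $c^+c^-\sim\delta Q_HQ_W$.

\textup{(b)} For non-zero rational $f\in\Pi_f$, we have $\langle f,f\rangle\sim\pi^w|P|^2/Q_W$. For a non-zero rational holomorphic form $f^H\in\Pi^H$, we have $\langle f^H,f^H\rangle\sim\pi^{-w}Q_H$.
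\end{lem}

\begin{proof}
As $\check\Pi=\Pi\otimes\omega^{-1}$, there is a perfect pairing $M\otimes M\to[\omega](-w)$. On the target $F_\infty=(-1)^{k+k'+w}=-1$. The vector $\eta_j$ pairs only with $F_\infty\eta_j$, so the pairing is alternating. Its Pfaffian shows that the comparison isomorphism of $M$ has determinant $\delta$. Let $e^\pm$ be a basis of $\bigwedge^2M_B^\pm$ and write
$$(\eta_w\pm F_\infty\eta_w)\wedge(\eta_{k+2}\pm F_\infty\eta_{k+2})=d^\pm e^\pm.$$
Reduction modulo $F^{k+2}$ gives $d^\pm c^\pm\sim Q_HQ_W$. The wedge product of the two equations gives $d^+d^-\delta\sim Q_HQ_W$. This proves (a).

If a class $\eta$ has type $(j,w-j)$ and rational image in $\gr^j_F$, the same holds for $F_\infty\overline\eta$. So $\pi^{-w}\int_S\eta\wedge\overline\eta$ is $\sim Q_H$ for $j=w$, and $\sim Q_W^{-1}$ for $j=k'+1$. Apply this to $(2\pi i)^w$ times the differential form of $f^H$, which is rational by the $q$-expansion principle, and to $[f]/P$.
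\end{proof}

Let $\Pi$ be of general type, let $n$ satisfy \eqref{range}, and put $\epsilon=(-1)^n$. The structure $\D(M,n)$ is defined by the exact sequence
$$0\to M_B(n)^+_\R\to(M_{dR}/F^n)_\R\to\Ext^1(\R,M(n))\to0.$$
Here $F^n=F^w$, and the first term maps isomorphically onto $(M_{dR}/F^{k+2})_\R$. Hence
\begin{equation}\label{D}
\Ext^1(\R,M(n))=(\gr_F^{k+2}M_{dR})_\R,\qquad\D(M,n)=\frac{1}{(2\pi i)^{2n}c^\epsilon}\,\gr_F^{k+2}M_{dR}.
\end{equation}
An extension represented by $x\in M_B(n-1)_\R^+$ corresponds to twice the component of $x$ of type $(k+2,k'+1)$.

\section{Computation of the regulator}

\subsection{The classes}
The restriction $\iota^*\V$ is the sum of the sheaves $(\Sym^p\boxtimes\Sym^q)(n-w)$, each once, where $n$ satisfies \eqref{range} and
$$p=n-k'-3-r,\qquad q=n-k-3+r,\qquad0\leq r\leq k-k'$$
(see \cite[\S4]{LSZ}). Beilinson's symbol \cite{Be2} attaches to $\phi\in I_{p+2}(1,\beta)$ a class in $H^1_{\mathcal M}$ of the modular curve with coefficients in $\Sym^p(p+1)$. For $p=0$ we assume $\beta\neq1$, and the class is a modular unit. Let $(e_l)$ be a weight basis of $\Sym^p$ for $\SO(2)$. In Deligne cohomology, the class is represented by a holomorphic $1$-form $\mathcal F$ and a function $\mathcal E$ with $2\partial\mathcal E=\mathcal F$. They are given by
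\begin{equation}\label{eis}
\mathcal F(X_2)=(2\pi i)^{p+1}C\,\E_{p+2}(\phi)\,e_{-p},\qquad\mathcal E=(2\pi i)^{p+1}\sum_{l}C_l\,\E_l(\phi)\,e_{-l},
\end{equation}
where $X_2$ spans the holomorphic tangent space and $C,C_l\in\Q(i)^\times$. See \cite[\S4.2]{Le}; for $p=0$ this is Kronecker's limit formula.

Take also $\phi'\in I_{q+2}(1,\beta')$. The cup product of the two symbols pushes forward to a class $z\in H^4_{\mathcal M}(S,\V(n))$. Let $\mathbf e$ be a Hecke operator which acts on $H^*(S,\V)$ as the projector onto the $\check\Pi_f$-part. It kills $H^4(S,\V)$, so the regulator of $\mathbf ez$ lies in $\Ext^1(\R,M(n))\otimes\check\Pi_f$. We define $\K(\Pi,n)$ as the span of the contractions of these regulators with the vectors of $\Pi_f$ defined over $E$. Here $\phi$ and $\phi'$ run over the $E$-valued sums of functions as above. The exchange of the two factors of $H$ is inner in $G$, so we may and do assume $p\geq q$ in this definition.

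\subsection{From the regulator to a global integral}

\begin{lem}\label{branch}
Let $Y=X_{(2,0)}\otimes X_{(-2,0)}\wedge X_{(0,-2)}$. For any $(p,q)$ as above, project $[f](Y)$ to $\Sym^p\boxtimes\Sym^q$ and pair it with $e_{-l}\boxtimes e_{-q}$. The result is zero unless $l=k-k'-q$. In that case it is a non-zero $\Q(i)$-multiple of $f_{q+2}$.
\end{lem}

\begin{proof}
Only the term of \eqref{cocycle} with $\mu=(l,q)$ contributes, which forces $l+q=k-k'$. The product $Y\cdot v_\mu^*$ of non-zero binary forms is non-zero, and its weight is $(-l,-q-2)$. It remains to see that $v_\mu$ has non-zero projection.

Let $x_\pm$ and $y_\pm$ be weight bases of the standard representations of the two factors of $H$, and let $\mathrm{St}$ be the sum of these. The primitive part $\bigwedge^2_0\mathrm{St}$ is spanned by the four vectors $x_\pm\wedge y_\pm$ and by $\Delta=x_-\wedge x_+-y_-\wedge y_+$. Our representation lies in $\Sym^{k-k'}\mathrm{St}\otimes\Sym^{k'}\bigwedge^2_0\mathrm{St}$. Map this space to $\C[x_\pm,y_\pm]$ by multiplication, with $x\wedge y\mapsto xy$ and $\Delta\mapsto1$. This map is $\SL_2\times\SL_2$-equivariant, so its part of bidegree $(p,q)$ is a multiple of the projection.

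The lowest weight vector of $\tau_{(k,-k')}$ is $y_+^{k-k'}\otimes(x_-\wedge y_+)^{k'}$. The positive root group of $K_\C$ acts by $y_+\mapsto y_++Tx_+$ and $x_-\mapsto x_--Ty_-$. So the images of the $v_\mu$ are, up to non-zero scalars, the coefficients of the powers of $T$ in
$$(y_++Tx_+)^{k-k'}(x_-y_++T+T^2x_+y_-)^{k'}.$$
The part of bidegree $(p,q)$ which does not involve $y_-$ is
$$\binom{k-k'}{r}\binom{k'}{n-k-3}\,T^{k-q}\,x_+^{k-k'-r}x_-^{n-k-3}y_+^q,$$
and this is not zero.
\end{proof}

For a holomorphic form $g$ of weight $\ell$ and $\phi\in I_j(\alpha,\beta)$, with $j+\ell\equiv k+k'\pmod 2$, put
$$Z(s;f,\phi,g)=\int_{\R_+^\times\backslash[H]}f_\ell(h)\,\E_{2b+1-\ell}(\phi,s)(h_1)\,g(h_2)\,dh.$$
Let $Z(f,\phi,g)$ be its value at $s=j/2$.

\begin{pro}\label{reg}
Let $x\in H^3(S,\V(n-1))$ represent the regulator of $\mathbf ez$. Then, up to a factor in $\Q(i)^\times$,
$$\int_Sx\wedge[f]=(2\pi i)^n\,Z(f,\phi,\E_{q+2}(\phi')).$$
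\end{pro}

\begin{proof}
By \cite[Thm.~2.25]{BCLR}, applied to $A^{k+k'}$, Deligne cohomology is computed by pairs $(T_1,T_2)$ of tempered currents, with $T_1\in F^n$ and $T_2$ valued in $\R(n-1)$. The differential is $(dT_1,dT_2-\mathrm{pr}\,T_1)$, where $\mathrm{pr}$ is the projection of $\C$ onto $\R(n-1)$. Gysin maps are given by push-forward, and such currents can be evaluated on rapidly decreasing forms.

Let $\xi$ be the second component of the cup product of $(\mathcal F,\mathcal E)$ and $(\mathcal F',\mathcal E')$. Then $x-\mathbf e\iota_*\xi=dT_2-\mathrm{pr}\,T_1$ for some pair $(T_1,T_2)$. The form $[f]$ is closed, so $dT_2$ kills it. Both $T_1$ and $\overline T_1$ kill it for reasons of type, since $n+k'+1>w$. The transpose of $\mathbf e$ fixes $[f]$. Thus
$$\int_Sx\wedge[f]=(2\pi i)^{1+w-n}\int\xi\wedge\iota^*[f],$$
where the powers of $2\pi i$ come from the Gysin map and from the Tate twist in the branching law.

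Only the $(1,0)$-part of $\xi$ contributes. By the formula for the cup product it is, up to sign,
$$\tfrac12(\mathcal E\mathcal F'-\mathcal F\mathcal E')=\mathcal E\mathcal F'-\partial(\mathcal E\mathcal E').$$
We have $\partial(\mathcal E\mathcal E')\wedge\iota^*[f]=d(\mathcal E\mathcal E'\iota^*[f])$, whose integral is zero by rapid decay. The remaining term is evaluated by \eqref{eis} and Lem.~\ref{branch}. The total exponent of $2\pi i$ is $1+w-n+p+q+2=n$.
\end{proof}

\section{Computation of the integral}

\subsection{Novodvorsky's integral}
Let $\Pi\in\mathcal G$. Suppose that $g$ belongs to a cuspidal or Eisenstein representation $\rho$ with central character $(\omega\alpha\beta)^{-1}$; for other central characters $Z$ vanishes. For a large finite set $T$ of primes we have \cite{No}, \cite[\S8]{LPSZ}
\begin{equation}\label{nov}
Z(s;f,\phi,g)=Z_\infty(s)\,Z_T(s)\,\frac{L^T(s,\Pi\times\rho\otimes\alpha)}{L^T(2s,\alpha/\beta)}.
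\end{equation}
Here $Z_T(s)$ is the integral of $W_f(h)\phi_s(h_1)W_g(h_2)$ over $H(\Q_T)$ modulo the centre and the upper unipotent subgroup. Its local factors are rational functions, and suitable data make them non-zero constants. Put
$$u=s+(\ell-1)/2,\qquad v=s-(\ell-1)/2.$$
Since $\Pi$ is tempered, $Z_T$ converges for $s>0$ if $\rho$ is cuspidal, and for $v>0$ if $g$ is an Eisenstein series. The next computation follows \cite{My2}.

\begin{lem}\label{arch}
For $1\leq\ell\leq k+3$, up to a factor in $\Q(i)^\times$,
$$Z_\infty(s)=2^{-4s}\,\pi^{4-2u-v}\,\Gamma(u+a)\Gamma(u+b)\Gamma(v+a).$$
\end{lem}

\begin{proof}
Put $N=\ell+k'+1$. By Moriyama's formula \cite[Prop.~7]{My1}, there is an embedding of $\tau$ in the Whittaker model with the following property. At $\diag(y_1^{1/2},y_2^{1/2},y_1^{-1/2},y_2^{-1/2})$, the vector defining $f_\ell$ takes, up to $\Q(i)^\times$, the value
\begin{multline}\label{mor}
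e^{-2\pi y_2}\iint(4\pi^3y_1)^{b+1-(z+\ell)/2}(4\pi y_2)^{\ell/2-z'}\,\frac{\Gamma(z+N)}{\Gamma(z)}\,\Gamma(\tfrac z2)\\
\times\Gamma(z'+\tfrac{z+1}2+k'+1)\,\Gamma(z'+\tfrac{z+1}2)\,\Gamma(-z')\,\frac{dz\,dz'}{(2\pi i)^2}.
\end{multline}
The contours are vertical, with $\mathrm{Re}\,z>0>\mathrm{Re}\,z'>-(\mathrm{Re}\,z+1)/2$. We must integrate this against $y_1^{s-1}y_2^{\ell/2-1}e^{-2\pi y_2}\,d^\times y_1\,d^\times y_2$.

By Mellin inversion, the integral in $y_1$ sets $z=2(v+b)-1$ and contributes $2(4\pi^3)^{1-s}$. The integral in $y_2$ gives $(4\pi)^{1-\ell/2}\Gamma(\ell-1-z')$. By Barnes' first lemma, the integral in $z'$ is then
$$\Gamma(v+a)\Gamma(v+b)\Gamma(u+a)\Gamma(u+b)/\Gamma(z+N).$$
We conclude by the duplication formula $\Gamma(z/2)\Gamma(v+b)=2^{1-z}\sqrt\pi\,\Gamma(z)$.
\end{proof}

For an integer $m$ and a character $\chi$, put
$$\lambda(m,\chi)=\frac{L(m-a,\Pi\otimes\chi)}{(2\pi i)^{2m}\ga(\chi)^2}.$$

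\begin{pro}\label{zeta}
Let $f$, $\phi\in I_j(\chi,\beta)$ and $\phi'\in I_\ell(1,\beta')$ be rational, with $j\geq\ell$ and $\omega\chi\beta\beta'=1$. Take $s=j/2$ in the definition of $u$ and $v$. Then
$$\ga(\chi)\,Z(f,\phi,\E_\ell(\phi'))=R\,\pi^{4-u}\,\delta^{-1}\,\lambda(u+a,\chi)\,\lambda(v+a,\chi\beta')$$
with $R$ rational. For suitable data, $R$ is a unit.
\end{pro}

\begin{proof}
We have $u\geq v\geq1/2$. The numerator in \eqref{nov} is $L^T(u,\Pi\otimes\chi)L^T(v,\Pi\otimes\chi\beta')$, and the missing Euler factors are rational units. The denominator is $\sim\pi^{u+v}\ga(\chi^2\omega\beta')$. By Lem.~\ref{arch}, $Z_\infty\sim\pi^{4-2u-v}$.

Now apply $\sigma$ to $Z_T$. This can be done term by term, because the local integrals are power series which represent rational functions. We have
$$\gamma'_\sigma\gamma_\sigma=\iota(\diag(t^2,t^{-1}),\diag(t,1)).$$
By \eqref{Wg} and \eqref{Wf}, translation by this element shows that $\sigma Z_T$ is the integral for the conjugate data times ${}^\sigma(\chi^{-2}\beta)(t)$. So $\ga(\chi^3\omega\beta')Z_T$ is rational. Multiplying the four contributions gives the formula.
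\end{proof}

\subsection{Critical values}
The two statements below are forms of results of \cite{Ha2,LPSZ}. We need their exact constants.

\begin{lem}\label{coh}
Let $g_1,g_2$ be rational holomorphic forms of weights $j,\ell\geq1$, with $j+\ell=2b+1$. For rational $f$, the number $\pi^{-k'-1}P^{-1}\int_{\R^\times_+\backslash[H]}f_\ell\,g_1g_2$ is rational.
\end{lem}

\begin{proof}
We work on toroidal compactifications. By the dual BGG complex \cite[Ch.~VI]{FC}, $\gr_F^{k'+1}H^3_{dR,c}$ is the $H^2$ of the subcanonical extension of the bundle attached to the dual of $\tau$. This bundle is a subquotient of $\Omega^1_S\otimes\gr_F^{k'}\V$. On the Shimura variety of $H$ it splits over $\Q$ into line bundles, one for each weight of $\tau$. The component $f_\ell$ of $[f]$ has values in
$$\Omega^2\otimes(\underline\omega^{-j}\boxtimes\underline\omega^{-\ell})(-k-1),$$
where $\underline\omega$ is the Hodge bundle. The Tate twist is forced by the weights, since $k+k'+j+\ell=2(k+1)$.

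Now pair the rational class $[f]/P$ with the rational section $(2\pi i)^{j+\ell}g_1g_2$ of $\underline\omega^{j}\boxtimes\underline\omega^{\ell}$. Serre's trace is $(2\pi i)^{-2}\int$, and the twist contributes $(2\pi i)^{-k-1}$. The total exponent is $j+\ell-k-3=-k'-1$.
\end{proof}

\begin{pro}\label{crit}
There are units $P^\pm$ of $E\otimes\C$ with
\begin{equation}\label{PP}
P\sim\pi^{4-a}\,\delta^{-1}P^+P^-
\end{equation}
and with the following property. For $(w+1)/2\leq m\leq k+2$ and any $\chi$, either $\lambda(m,\chi)=0$, or $\lambda(m,\chi)\sim P^\epsilon$ with $\epsilon=(-1)^m\chi(-1)$. For $m=k+2$, the second case occurs for infinitely many $\chi$ of each parity.
\end{pro}

\begin{proof}
At a given embedding, $L(b,\Pi\otimes\chi)\neq0$ for infinitely many $\chi$ of each parity. For $b\geq1$ this is due to Jacquet and Shalika. For $b=1/2$ it is \cite[Thm.~1]{RY} if $\Pi$ is of general type, and follows from \cite{Ro} if $\Pi$ is endoscopic.

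Given $(m,\chi')$, choose such a $\chi$ with $(-1)^k\chi(-1)=-(-1)^m\chi'(-1)$, with $\chi\neq\chi'$, and with $\omega\chi\chi'\neq1$. Apply Prop.~\ref{zeta} and Lem.~\ref{coh} with $\ell=k+3-m$, $j=2b+1-\ell$ and $\beta'=\chi'/\chi$. Then $u=b$, and we find that
$$\pi^{4-a}\,\delta^{-1}\lambda(k+2,\chi)\,\lambda(m,\chi')/P$$
is rational. So if $\lambda(m,\chi')$ is non-zero at one embedding, it is non-zero on the $\Gamma$-orbit of that embedding. By complex conjugation it is then a unit. One $\chi$ serves for any two pairs $(m,\chi')$ of the same sign, and the proposition follows.
\end{proof}

\section{Periods}

The aim of this section is the following relation.

\begin{thm}\label{period}
If $\Pi$ is of general type, then $P^+P^-\sim c^+c^-$.
\end{thm}

Choose an endoscopic $\Pi'\in\mathcal G$ with the same central character as $\Pi$. Choose a prime $d\equiv3\pmod4$ at which both are unramified, and let $\mu$ be the character of $\Q(\sqrt{-d})$. Let $\mathcal L(\Pi)=L(1,\Pi,\mathrm{std}\otimes\mu)$ be the value of the twisted $L$-function of degree five, and define $\mathcal L(\Pi')$ likewise. These values are finite because $\mu$ is ramified at $d$. They are non-zero by the theorem of Jacquet and Shalika.

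\subsection{Theta lifts}
We pass to $\Sp_4$ and $\SL_2$. Put $\sigma*f=\gamma_\sigma\cdot{}^\sigma\!f$, and use $\diag(t,1)$ in the same way on $\GL_2$. In this section, rationality of forms on $\Sp_4$ and $\SL_2$ refers to this action. On holomorphic forms it is the action on the usual Fourier coefficients. On $\Pi_f$ it is given by
\begin{equation}\label{star}
\sigma W_f(g)=W_{\sigma*f}(\gamma'_\sigma\,\gamma_\sigma g\gamma_\sigma^{-1}).
\end{equation}
By 2.4, traces over the identity component are equivariant for this action. Hence Lem.~\ref{per}(b) and Lem.~\ref{coh} hold for integrals over $[\Sp_4]$ and $[\SL_2\times\SL_2]$.

Let $X$ be a quadratic space of dimension six and character $\mu$. The group $\Gamma$ acts on the values of Schwartz functions on $X(\A_f)^2$. Since $\sigma$ replaces $\psi(x)$ by $\psi(tx)$, the Weil representation satisfies
\begin{equation}\label{weil}
\sigma(g\varphi)=(\gamma_\sigma g\gamma_\sigma^{-1})\,\sigma\varphi.
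\end{equation}
Let $\theta(f,\varphi)$ be the integral of the theta kernel of $\varphi$ against $\overline f$. Let $\Sigma$ be a cuspidal constituent of the restriction to $\Sp_4(\A)$ of $\Pi$, $\Pi'$ or $\Pi^H$. We use three known facts.

First, at a finite place, the dimensions of first occurrence of $\Sigma$ in the two Witt towers of character $\mu$ add up to $12$ \cite{SZ}. At $d$ both are equal to $6$. Indeed, an earlier occurrence would force the unramified parameter of $\Sigma_d$ to contain $\mu_d$ \cite[Thm.~4.1]{AG}. In particular, the global lift of $\Sigma$ to $\mathrm O(X)$ is cuspidal or zero.

Second, the Rallis inner product formula \cite[\S11]{GQT} holds. With Tamagawa measures, and up to $\Q^\times$, it reads
\begin{equation}\label{rallis}
\|\theta(f,\varphi)\|^2=\frac{L^T(1,\Sigma,\mathrm{std}\otimes\mu)}{L^T(3,\mu)\zeta^T(2)\zeta^T(4)}\int_{\Sp_4(\R\times\Q_T)}\langle g\varphi,\varphi\rangle\overline{\langle gf,f\rangle}\,dg.
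\end{equation}
The denominator is $\sim\pi^9\sqrt d$.

Third, the local integrals converge absolutely, since $\Sigma$ is tempered. At a finite place, the integral is not identically zero if the local lift is non-zero \cite[Prop.~11.6]{GQT}. It is also a value of a rational function. By \eqref{weil}, the integral over $\Sp_4(\Q_T)$ is therefore a rational multiple of $\langle f,f\rangle$ for rational data and the measure of 2.3.

We shall apply the next lemma to $\Sp_4$ and to a quasi-split group $\SO(X)$.

\begin{lem}\label{proj}
Let $\Phi\neq0$ be a rational holomorphic form in a cuspidal representation whose transfer to $\GL_5$ or $\GL_6$ is a sum of distinct self-dual cuspidal representations, one of them of odd degree. For any rational holomorphic modular form $\Psi$ of the same weight, $\langle\Psi,\Phi\rangle/\langle\Phi,\Phi\rangle$ is rational.
\end{lem}

\begin{proof}
Such Hecke eigenvalues do not occur in Eisenstein series, and the representation has multiplicity one \cite[Thm.~1.5.2]{Ar}. So the orthogonal projection onto it is the isotypic projection, which commutes with $\Gamma$. An invariant Hermitian form on an irreducible representation is unique up to a scalar. Since $E$ is CM, it is a multiple of a rational one.
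\end{proof}

\subsection{The holomorphic member}

\begin{pro}\label{hol}
We have $\mathcal L(\Pi)\sim\pi^3\sqrt d\,Q_H$.
\end{pro}

\begin{proof}
Let $\Sigma$ be a constituent of $\Pi^H$ containing a rational holomorphic form $f\neq0$. At each finite place, choose a local space to which $\Sigma$ lifts, unramified at almost all places. Both choices are allowed at $d$. So we may assume that these spaces come from a positive definite $X$.

Take $\varphi_\infty$ to be the Gaussian times a pluriharmonic polynomial of type $(k,k')$ with rational coefficients. Take $\varphi_f$ rational. For $h\in\mathrm O(X)(\A_f)$, the theta kernel is then a holomorphic form of weight $(k+3,k'+3)$ with rational Fourier coefficients. By Lem.~\ref{proj}, $\theta(f,\varphi)(h)$ is a rational multiple of the Tamagawa norm $\langle f,f\rangle_{\mathrm{Tam}}$. By Schur orthogonality on $\mathrm O(X)(\R)$, the left side of \eqref{rallis} is a rational multiple of $\langle f,f\rangle_{\mathrm{Tam}}^2$.

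The function $\varphi_\infty$ generates the discrete series $\Sigma_\infty$. So the archimedean integral is $\|\varphi_\infty\|^2$ divided by the formal degree. We have $\|\varphi_\infty\|^2\in\pi^{-k-k'}\Q^\times$, and the formal degree is rational for $\pi^{-3}$ times the measure of 2.3. Choose the data so that the finite integrals do not vanish. Then
$$\langle f,f\rangle_{\mathrm{Tam}}\sim\mathcal L(\Pi)/(\pi^{w+6}\sqrt d).$$
By Lem.~\ref{per}(b), the left side is $\sim\pi^{-w-3}Q_H$.
\end{proof}

\subsection{The generic member}

\begin{pro}\label{gen}
We have $\dfrac{P(\Pi)}{\mathcal L(\Pi)Q_W(\Pi)}\sim\dfrac{P(\Pi')}{\mathcal L(\Pi')Q_W(\Pi')}$.
\end{pro}

\begin{proof}
By a \emph{constant} we mean a complex number depending only on $k$, $k'$ and $d$. Write $\approx$ for $\sim$ up to a non-zero constant. We prove $P\approx\mathcal LQ_W$ by an argument which applies to both $\Pi$ and $\Pi'$.

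\emph{Step 1: the lift.} Put $(j,\ell)=(2b,1)$. For holomorphic $g_1,g_2$ of these weights, put
$$\mathcal I(f)=\int_{[\SL_2\times\SL_2]}f_\ell\,g_1g_2.$$
By Prop.~\ref{zeta} and Prop.~\ref{crit}, for suitable $g_1,g_2$ this functional is non-zero on some cuspidal constituent $\Sigma$ of $\Pi$. These constituents are conjugate under $G(\Q)=H(\Q)\Sp_4(\Q)$ \cite[Ch.~4]{HS}. So we may assume that $\Sigma$ is the unique one which is generic for the character of 2.1. By \eqref{star}, this choice is compatible with $\Gamma$.

Let $X$ be the sum of two hyperbolic planes and the norm form of $\Q(\sqrt{-d})$. Its signature is $(4,2)$. All local lifts of $\Sigma$ are non-zero. This was seen above at $d$. At the other finite places the norm form represents $\pm1$, and it follows from genericity \cite[\S2]{GRS}, \cite[Thm.~4.1]{AG}. At infinity it follows from \cite{Li}: the integral in \eqref{rallis} is non-zero on the joint harmonics of type $\tau$, and the lift is the sum of a holomorphic and an antiholomorphic discrete series. The lowest type $\tau'$ of the former has weight $(k',0)$ for $\SO(4)$ and $k+4$ for $\SO(2)$.

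So $\Theta=\theta(\Sigma)$ is cuspidal and irreducible, and it lifts back to $\Sigma$. By the conservation relation \cite{SZ}, no local component of $\Theta$ lifts to $\Sp_4$ after a twist by $\det$. Hence $\Theta$ stays irreducible on $\SO(X)$, and we may lift back by integrating over $[\SO(X)]$. The transfer of $\Theta$ is $(\mathrm{std}\otimes\mu)\boxplus1$, so Lem.~\ref{proj} applies to it.

Fix an isotropic vector $x_0\in X$. Let $N$ be the unipotent radical of its stabilizer, and let $m(t)$ be the element of the split centre of a Levi subgroup which multiplies $x_0$ by $t$. The group $\Gamma$ acts on holomorphic forms on $\SO(X)$, commuting with $\SO(X)(\A_f)$. By the $q$-expansion principle \cite{Ha1}, the finite parts of the Fourier coefficients along $N$ satisfy
\begin{equation}\label{qexp}
\sigma c_\Phi(h)=c_{{}^\sigma\Phi}(m(t)h).
\end{equation}
By \eqref{weil} and multiplicity one, the family of representations $\Theta$ is equivariant. From now on, $\Phi$ is a rational holomorphic form in $\Theta$ and $\varphi_f$ is rational. The function $\varphi_\infty$ runs over a fixed basis of the joint harmonics $\tau\otimes\tau'$. Thus $\theta(\Phi,\varphi)$ is an element of $\Sigma_f$.

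\emph{Step 2: $\theta(\Phi,\varphi)$ is rational up to a non-zero constant.} We compute its Whittaker function, as in \cite{Mo}. Fix $y_0\perp x_0$ on which the quadratic form is $-1$. The Whittaker coefficient of the theta kernel is a sum over the pairs of orthogonal vectors $(x,y)$ with $x$ isotropic and $y$ of norm $-1$. The terms with $x=0$ are killed by the integration over the short root. The others form the orbit of $(x_0,y_0)$. Its stabilizer is $R\ltimes N_0$, where $R$ is a definite $\SO(3)$ and $N_0$ has codimension one in $N$.

On unfolding, the integration over the short root completes $N_0$ to $N$. This produces the Fourier coefficient of $\Phi$ of index $y_0$, averaged over $[R]$. The space $\tau'$ has a single $R(\R)$-invariant line. So this average is a fixed function at infinity times a function $c_\Phi(h_f)$. The latter is a finite $\Q$-linear combination of Fourier coefficients, and it satisfies \eqref{qexp}. We obtain
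$$W_{\theta(\Phi,\varphi)}(g)=C\int_{RN(\A_f)\backslash\SO(X)(\A_f)}\overline{c_\Phi(h)}\int_{\A_f}(g\varphi_f)\big(h^{-1}x_0,h^{-1}(y_0+zx_0)\big)\psi(z)\,dz\,dh.$$
The constant $C$ comes from the archimedean integral. It is non-zero because $\Sigma$ is generic.

The inner integral has compact support in $h$. Indeed, in Iwasawa coordinates, the first argument bounds the $\GL_1$-component on one side, and the Fourier transform bounds it on the other. The orbit of $y_0$ in $x_0^\perp/x_0$ is closed. So the formula is a finite sum. Apply $\sigma$, and change variables by $z\mapsto t^{-1}z$ and $h\mapsto m(t)^{-1}h$. By \eqref{qexp} and \eqref{weil}, we get the same expression for ${}^\sigma\Phi$, $\sigma\varphi_f$ and $\gamma_\sigma g\gamma_\sigma^{-1}$, with the first argument multiplied by $t$. This multiplication is the action of $\mu(t)\gamma'_\sigma$. By \eqref{star}, $\ga(\mu)C^{-1}\theta(\Phi,\varphi)$ is rational.

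\emph{Step 3: $P\approx\langle\Phi,\Phi\rangle$.} We compute $\mathcal I(\theta(\Phi,\varphi))$ for rational $g_1,g_2$, by exchanging the integrations. We may assume $\varphi_f=\varphi_1\otimes\varphi_2$.

The Fock model for $\SL_2\times\mathrm O(4,2)$ is the ring of polynomials in four positive variables $x$ and two isotropic negative variables $z,\overline z$. The weight under $\SL_2$ is $1$ plus the degree in $x$ minus the degree in $z,\overline z$. On polynomials free of $\overline z$, the raising operators of $\mathfrak{so}(4,2)$ are the multiplications by the $x_iz$. The joint harmonics $\tau\otimes\tau'$ have degree $k'$ in the positive variables and are free of the $\overline z$. So those of weight $(-j,-\ell)$ have the form
$$\sum D_1(z_1^{j+1})\,D_2(z_2^{\ell+1}),$$
where $D_1,D_2$ are polynomials in the raising operators, of total degree $k'$.

Each factor has non-zero weight under $\SO(2)\subset\SO(4,2)$. Hence its $\SL_2$-translates vanish at the origin, and its theta series decreases rapidly on $[\SL_2]$, with moderate growth on $[\SO(X)]$. The exchange is thus legitimate, and
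$$\mathcal I(\theta(\Phi,\varphi))=\Big\langle\sum D_1\Psi_1\cdot D_2\Psi_2,\ \Phi\Big\rangle.$$
Here $\Psi_1$ and $\Psi_2$ are the integrals of $g_1$ and $g_2$ against the kernels of $z^{j+1}\otimes\varphi_1$ and $z^{\ell+1}\otimes\varphi_2$.

These are additive lifts. By \cite[Thm.~14.3]{Bo} they are holomorphic, of weights $j+1$ and $\ell+1$. Up to a constant, their non-constant Fourier coefficients are divisor sums of the coefficients of the vector-valued form attached to $(g_i,\varphi_i)$, weighted by values of $\psi$ along the line of $x_0$. Those coefficients are equivariant by \eqref{weil}, and $\sigma$ acts on the values of $\psi$ as $m(t)$ does. So the $\Psi_i$ are rational up to constants.

Both weights are at least $2$, so the corresponding generalized Verma modules are irreducible and unitary. Their tensor product is a direct sum of lowest weight modules, indexed by the types in the symmetric algebra of the raising operators. The type $\tau'$ occurs once. Its lowest vector is the Rankin--Cohen bracket $[\Psi_1,\Psi_2]$ of order $k'$. This is a homogeneous bidifferential operator on the tube domain, with constant rational coefficients. So $[\Psi_1,\Psi_2]$ is holomorphic, and rational up to a constant. The other summands pair to zero with $\Phi$. Thus $\mathcal I(\theta(\Phi,\varphi))$ is a constant times $\langle[\Psi_1,\Psi_2],\Phi\rangle$.

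By Step 1, we can choose the rational data so that this number is not zero. By Lem.~\ref{proj} it is $\approx\langle\Phi,\Phi\rangle$. By Step 2 and Lem.~\ref{coh} it is $\approx P$.

\emph{Step 4: conclusion.} Let $f\in\Sigma_f$ be rational. We have $\langle\theta(f,\varphi),\Phi\rangle=\langle\theta(\Phi,\varphi),f\rangle$. By Step 2, this is a fixed constant times a rational multiple of $\langle f,f\rangle$, for every rational $\Phi$. So, up to a constant, $\theta(f,\varphi)$ is $\langle f,f\rangle/\langle\Phi,\Phi\rangle$ times a rational form. Choose it non-zero. Then \eqref{rallis} gives
$$\langle f,f\rangle^2/\langle\Phi,\Phi\rangle\approx\mathcal L\,\langle f,f\rangle.$$
By Step 3 we get $\langle f,f\rangle\approx\mathcal LP$, and also $\overline P\approx P$. Lem.~\ref{per}(b) now gives $P\approx\mathcal LQ_W$.
\end{proof}

\subsection{The endoscopic case}

\begin{pro}\label{endo}
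We have $P^+(\Pi')P^-(\Pi')\sim\delta\,\mathcal L(\Pi')\,Q_W(\Pi')/(\pi^3\sqrt d)$.
\end{pro}

\begin{proof}
Let $\rho_1\boxplus\rho_2$ be the transfer of $\Pi'$. Put $M_1=M(\rho_1)$ and $M_2=M(\rho_2)(-k'-1)$. These motives have rank two, weight $w$ and determinant $[\omega](-w)$. Define their periods $Q_1$ and $Q_2$ in the same way as $Q_H$. As in Lem.~\ref{per}, we have
$$c^+(M_i)c^-(M_i)\sim(2\pi i)^{-w}\ga(\omega)Q_i,\qquad Q_1\sim\pi^w\langle f_1,f_1\rangle,$$
where $f_1$ is the newform of $\rho_1$. Deligne's conjecture is known for the twists of $M_i$ \cite[\S7]{De}. Hence $P^+P^-\sim\delta Q_1Q_2$.

Next, $\mathcal L(\Pi')=L(1,\mu)L(1,\rho_1\times\check\rho_2\otimes\mu)$. The second factor is a critical value of the Rankin product of two forms whose characters are inverse to each other. By \cite[Thm.~4]{Sh} it is $\sim\pi^{w+2}\langle f_1,f_1\rangle$. So $\mathcal L(\Pi')\sim\pi^3\sqrt d\,Q_1$.

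It remains to show that $Q_W(\Pi')\sim Q_2$. Take $(p,q)=(0,k-k')$. Pull back from the second modular curve and push forward to $S$. This gives maps $M_2\to M(\Pi')$ which respect the Betti and de Rham structures. Let $g\in\check\rho_2$ be holomorphic. By Lem.~\ref{branch}, the image of its class pairs with $[f]$ to a non-zero multiple of $\int f_{2b+1}(h)g(h_2)\,dh$.

Now take $\alpha=\beta=1$ in \eqref{nov}. The function $L^T(s,\Pi'\times\check\rho_2)$ has a pole at $s=1$, and $Z_\infty(1)\neq0$ by Lem.~\ref{arch}. So $Z(s;f,\phi,g)$ has a pole there for suitable data. The residue of $\E_0(\phi,s)$ is constant, so the integral above is not identically zero. One of the maps $M_2\to M(\Pi')$ is therefore an isomorphism.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{period}]
By \eqref{PP} and Prop.~\ref{gen}, the relation of Prop.~\ref{endo} also holds for $\Pi$. Then Prop.~\ref{hol} gives $P^+P^-\sim\delta Q_HQ_W$. We conclude by Lem.~\ref{per}(a).
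\end{proof}

\section{The main result}

\begin{proof}[Proof of Thm.~\ref{main}]
Given a sign $\epsilon$, choose $(m,\chi)$ as in Prop.~\ref{crit}, with $\lambda(m,\chi)\sim P^\epsilon$. Since $c^\pm(M\otimes[\chi])\sim\ga(\chi)^2c^{\pm\chi(-1)}(M)$, we have
$$\kappa^\epsilon:=\frac{c^+(M\otimes[\chi](m))}{L(M\otimes[\chi],m)}\sim\frac{c^\epsilon}{P^\epsilon}.$$
This element lies in $E(\chi)\otimes\R$. By \eqref{descent}, its class does not depend on $(m,\chi)$. In particular the class is fixed by $\mathrm{Gal}(E(\chi)/E)$, and by Hilbert's Theorem 90 it has a representative in $(E\otimes\R)^\times$. Part (ii) is now clear, and (iii) follows from Thm.~\ref{period} and \eqref{descent}.

For (i), let $\epsilon=(-1)^n$. Consider the regulator attached to rational $\phi$, $\phi'$ and $f$. Under \eqref{D}, its coordinate in a basis of $\gr_F^{k+2}M_{dR}$ is $\sim\pi^{-w}P^{-1}\int_Sx\wedge[f]$. Apply Prop.~\ref{reg}, then Prop.~\ref{zeta} with $j=p+2$, $\ell=q+2$ and $\chi=1$. Here $u=n-a$ and $v=b-r$. By \eqref{PP}, the coordinate is
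$$\sim R\,\frac{\pi^{4-a}\delta^{-1}\lambda(n,1)\,\lambda(k+2-r,\beta')}{P}\sim R\,\frac{\lambda(n,1)\,\lambda(k+2-r,\beta')}{P^+P^-}.$$
We have $\beta'(-1)=(-1)^q$ and $k+2-r=n-q-1$. So $\lambda(k+2-r,\beta')$ is either zero or $\sim P^{-\epsilon}$. The coordinate is thus a rational multiple of
$$\frac{\lambda(n,1)}{P^\epsilon}\sim\frac{\kappa^\epsilon L(M,n)}{(2\pi i)^{2n}c^\epsilon}.$$
By \eqref{D} and \eqref{descent}, this proves $\K(\Pi,n)\subset\kappa^\epsilon L(M,n)\D(M,n)$.

For equality, take $r=0$. By Prop.~\ref{crit}, there is a character $\beta'\neq1,\omega^{-1}$ of parity $(-1)^q$ with $\lambda(k+2,\beta')\neq0$. Choose the data so that $R$ is a unit. The value $L(M,n)$ is a unit, being given by convergent Euler products. So the coordinate is not zero.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{odd}]
Let $c$ be the complex conjugation of $E$ and let $E_0$ be its fixed field. The conjugate of $\Pi$ under $c$ is $\check\Pi=\Pi\otimes\omega^{-1}$, and $\omega(-1)=(-1)^{k+k'}=-1$. By (ii),
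$$(c\otimes1)\,\kappa^\epsilon(\Pi)=\kappa^\epsilon(\check\Pi)=\kappa^{-\epsilon}(\Pi).$$
By (iii), the norm of $\kappa^\epsilon(\Pi)$ to $E_0\otimes\R$ lies in $E^\times$, hence in $E_0^\times$. Restricting the coefficients replaces both the $L$-value and the ratio of $\det\K$ to $\D$ by their norms. So (i) gives (B) with coefficients in $E_0$, and then in $\Q$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{imag}]
Let $\mathbb F$ be an imaginary abelian field, and let $E'$ be generated over $E$ by the values of its characters. Over $E'$, the motive $\mathrm{Res}_{\mathbb F/\Q}M_{\mathbb F}$ is the sum of the $M(\Pi\otimes\chi)$, where $\chi$ runs over these characters. Each $\chi\circ\nu$ is a locally constant function on the scheme $S_{\mathbb F}$. Multiplication by these functions turns the classes which span $\bigoplus_\chi\K(\Pi\otimes\chi,n)$ into motivic classes for $M$ over $\mathbb F$. The resulting space is stable under $\mathrm{Gal}(E'/E)$, so it descends to $E$.

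Exactly half of the $\chi$ are odd. By (i) and (ii), the determinant of this space differs from the predicted one by $(\kappa^+\kappa^-)^{[\mathbb F:\Q]/2}$. We conclude by (iii) and \eqref{descent}.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{nonzero}]
Take $k=\lceil N/2\rceil$ and $k'=\lfloor N/2\rfloor$, so that $n$ satisfies \eqref{range}. Choose a Hilbert newform of weight $(w+1,2b+1)$ over a real quadratic field, whose central character factors through the norm. Its automorphic induction to $\GL_4$ is cuspidal, and it is the transfer of some $\Pi\in\mathcal G$. By Thm.~\ref{main}(i), $H^4_{\mathcal M}(S,\V(n))$ is not zero. This space is a direct summand of $H^{N+4}_{\mathcal M}(A^N,\Q(n))$.
\end{proof}

\begin{thebibliography}{BCLR}
\bibitem[Ar]{Ar} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[AG]{AG} H.~Atobe, W.~T.~Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).
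\bibitem[Be1]{Be1} A.~Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[Be2]{Be2} A.~Beilinson, \emph{Higher regulators of modular curves}, Contemp. Math. 55 (1986).
\bibitem[Bo]{Bo} R.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
\bibitem[BCLR]{BCLR} J.~I.~Burgos Gil, A.~Cauchi, F.~Lemma, J.~Rodrigues Jacinto, \emph{Tempered currents and Deligne cohomology of Shimura varieties, with an application to $\mathrm{GSp}_6$}, arXiv:2204.05163.
\bibitem[Ca]{Ca} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[Ch]{Ch} S.-Y.~Chen, \emph{On Deligne's conjecture for symmetric sixth $L$-functions of Hilbert modular forms}, arXiv:2110.06261.
\bibitem[CI]{CI} S.-Y.~Chen, A.~Ichino, \emph{On Petersson norms of generic cusp forms and special values of adjoint $L$-functions for $\mathrm{GSp}_4$}, arXiv:1902.06429.
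\bibitem[De]{De} P.~Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, part 2 (1979).
\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fr]{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup. 31 (1998).
\bibitem[GQT]{GQT} W.~T.~Gan, Y.~Qiu, S.~Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem[GT]{GT} T.~Gee, O.~Ta\"ibi, \emph{Arthur's multiplicity formula for $\mathrm{GSp}_4$ and restriction to $\mathrm{Sp}_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[GRS]{GRS} D.~Ginzburg, S.~Rallis, D.~Soudry, \emph{Periods, poles of $L$-functions and symplectic-orthogonal theta lifts}, J. reine angew. Math. 487 (1997).
\bibitem[Ha1]{Ha1} M.~Harris, \emph{Arithmetic vector bundles and automorphic forms on Shimura varieties II}, Compositio Math. 60 (1986).
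\bibitem[Ha2]{Ha2} M.~Harris, \emph{Occult period invariants and critical values of the degree four $L$-function of $\mathrm{GSp}(4)$}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[HK]{HK} M.~Harris, S.~Kudla, \emph{Arithmetic automorphic forms for the nonholomorphic discrete series of $\mathrm{GSp}(2)$}, Duke Math. J. 66 (1992).
\bibitem[HS]{HS} K.~Hiraga, H.~Saito, \emph{On $L$-packets for inner forms of $\mathrm{SL}_n$}, Mem. Amer. Math. Soc. 215 (2012).
\bibitem[HP]{HP} A.~Horawa, K.~Prasanna, \emph{Motivic action for Siegel modular forms}, arXiv:2307.04115.
\bibitem[Le]{Le} F.~Lemma, \emph{On higher regulators of Siegel threefolds II: the connection to the special value}, Compositio Math. 153 (2017).
\bibitem[Li]{Li} J.-S.~Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. 61 (1990).
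\bibitem[LPSZ]{LPSZ} D.~Loeffler, V.~Pilloni, C.~Skinner, S.~L.~Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\mathrm{GSp}_4$}, Duke Math. J. 170 (2021).
\bibitem[LR]{LR} D.~Loeffler, \'O.~Rivero, \emph{Algebraicity of $L$-values for $\mathrm{GSp}_4\times\mathrm{GL}_2$ and $\mathrm{GSp}_4\times\mathrm{GL}_2\times\mathrm{GL}_2$}, arXiv:2303.16114.
\bibitem[LSZ]{LSZ} D.~Loeffler, C.~Skinner, S.~L.~Zerbes, \emph{Euler systems for $\mathrm{GSp}(4)$}, J. Eur. Math. Soc. 24 (2022).
\bibitem[LZ]{LZ} D.~Loeffler, S.~L.~Zerbes, \emph{On the Bloch--Kato conjecture for $\mathrm{GSp}(4)$}, arXiv:2003.05960.
\bibitem[Mo]{Mo} K.~Morimoto, \emph{On the theta correspondence for $(\mathrm{GSp}(4),\mathrm{GSO}(4,2))$ and Shalika periods}, Represent. Theory 18 (2014).
\bibitem[My1]{My1} T.~Moriyama, \emph{Entireness of the spinor $L$-functions for certain generic cusp forms on $\mathrm{GSp}(2)$}, Amer. J. Math. 126 (2004).
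\bibitem[My2]{My2} T.~Moriyama, \emph{$L$-functions for $\mathrm{GSp}(2)\times\mathrm{GL}(2)$: archimedean theory and applications}, Canad. J. Math. 61 (2009).
\bibitem[No]{No} M.~Novodvorsky, \emph{Automorphic $L$-functions for the symplectic group $\mathrm{GSp}(4)$}, Proc. Sympos. Pure Math. 33, part 2 (1979).
\bibitem[RY]{RY} M.~Radziwi{\l}{\l}, L.~Yang, \emph{Non-vanishing of twists of $\mathrm{GL}_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.
\bibitem[Ro]{Ro} D.~Rohrlich, \emph{$L$-functions and division towers}, Math. Ann. 281 (1988).
\bibitem[Sh]{Sh} G.~Shimura, \emph{On the periods of modular forms}, Math. Ann. 229 (1977).
\bibitem[SZ]{SZ} B.~Sun, C.-B.~Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem[We]{We} R.~Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque 302 (2005).
\end{thebibliography}

\end{document}
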